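\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Len}{Len}

\begin{document}

\title[The Bethe--Sommerfeld property for periodic metrics]{Almost every nearly flat periodic metric has finitely many spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Riemannian analogue of the Bethe--Sommerfeld conjecture in every dimension $n\ge3$. For all large $r$, almost every periodic $C^r$ metric on $\R^n$ near a flat one has a half-line in its spectrum. This holds within each conformal class. Metrics with finitely many gaps are also dense among the smooth nearly flat metrics. The main step is deterministic: for every nearly flat metric, a gap at high energy forces two Bloch eigenvalues to be extremely close on a comparatively large set of quasimomenta. The proof needs no description of the resonant part of the geodesic flow.
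\end{abstract}
\maketitle
\tableofcontents

\section{\textbf{Introduction}}

The Laplacian of a complete Riemannian metric $g$ is essentially self-adjoint, and we write $\Spec(g)$ for the $L^2$ spectrum of $-\Delta_g$. In this paper the manifold is $\R^n$ and $g$ is periodic, that is, lifted from the torus $\T=\R^n/2\pi\Z^n$. The whole spectrum is then essential, and it is a locally finite union of closed intervals.

\begin{definition}
A gap is a bounded component of $\R\setminus\Spec(g)$. A periodic metric has the Bethe--Sommerfeld property if it has finitely many gaps, or equivalently if $\Spec(g)$ contains a half-line.
\end{definition}

Asymptotically nonnegative Ricci curvature rules out gaps, by J. Wang \cite{wang} and Z. Lu and D. Zhou \cite{luzhou}, but among periodic metrics on $\R^n$ this covers only the flat ones. Gaps do occur in general. After examples in \cite{dh,green,post,lp,khra}, R. Schoen and H. Tran \cite{st} showed that every noncompact covering of a compact manifold carries lifted metrics with any finite number of gaps or more. These constructions concern a bounded range of energies.

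For Schr\"odinger operators the high energies are understood. The conjecture of Bethe and Sommerfeld was proved in dimensions two, three and four in \cite{popskr,dt,skr,hm}, and then in general by L. Parnovski; see also O. Veliev \cite{veliev}.

\begin{theorem}\cite{par}\label{parnovski}
If $n\ge2$ and $V$ is smooth, real and periodic on $\R^n$, then the spectrum of $-\Delta+V$ contains a half-line.
\end{theorem}

Schoen and Tran raised the corresponding problem for metrics.

\begin{question}\cite{st}
Is there a version of Theorem \ref{parnovski} for Riemannian metrics?
\end{question}

Parnovski and A. Sobolev \cite{ps} extended Theorem \ref{parnovski} to perturbations of $-\Delta$ of any order less than two. A change of metric has order exactly two. However small it is, it moves the eigenvalues near $E$ by amounts comparable to $E$, while the bands have length $O(\sqrt E)$. It also changes the classical dynamics, so that the resonant zones occupy a fixed proportion of phase space at all energies. For operators with variable leading coefficients, the positive results that we know in the literature rely on special structure, such as separation of variables \cite{vor}. We refer to \cite{kuch} for a survey. In the opposite direction, H. Ammari, Y. Gao and J. Qiu \cite{agq} have recently used thin layers to construct periodic divergence form operators on $\R^2$ with infinitely many gaps.

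We answer the question affirmatively for almost every metric near a flat one, in all dimensions $n\ge3$. Let $\psi$ run over the real trigonometric basis $1$, $\cos m\cdot x$, $\sin m\cdot x$ of $L^2(\T)$, and put $|\psi|=1+|m|$. Given numbers $0<b_\psi\le1$, consider the random function
\begin{equation}\label{random}
f=\sum_\psi b_\psi X_\psi\,\psi,
\end{equation}
where the $X_\psi$ are independent and uniformly distributed on $[-1,1]$.

\begin{theorem}\label{main1}
Let $n\ge3$. There is an integer $r_0=r_0(n)$ such that every constant metric $g_0$ on $\T$ has a $C^{r_0}$ neighborhood $\U$ with the following property. Let $r\ge r_0$ be an integer, let $g$ be any $C^r$ metric on $\T$, and take $b_\psi=b|\psi|^{-r-n-1}$ with $0<b\le1$. Then
\[
\mathbb P\big\{e^{2f}g\in\U\ \text{ and }\ [\Lambda,\infty)\not\subset\Spec(e^{2f}g)\big\}=O(\Lambda^{-r/8})\quad\text{as }\Lambda\to\infty .
\]
In particular, if $g\in\U$ and $b$ is small, then $e^{2f}g$ almost surely has the Bethe--Sommerfeld property.
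\end{theorem}

The law of $f$ is compactly supported in $C^r$ and does not depend on $g$. If metrics are parametrized by their matrix logarithms, then multiplication by $e^{2f}$ is a translation. So the theorem says that the Bethe--Sommerfeld property is prevalent in $\U\cap C^r$, in the sense of B. Hunt, T. Sauer and J. Yorke \cite{hsy}. Our second result treats smooth metrics, with the same neighborhood.

\begin{theorem}\label{main2}
For every smooth $g\in\U$ there is $f\in C^\infty(\T)$ such that $e^{2tf}g$ has the Bethe--Sommerfeld property for almost every $t$ near $0$. In particular the property is $C^\infty$ dense among the smooth metrics in $\U$, within each conformal class.
\end{theorem}

Both theorems come from a statement about all metrics in $\U$. Let $H(k)$, $k\in\R^n/\Z^n$, be the Bloch fibres of $H=-\Delta_g$.

\begin{theorem}\label{main3}
There is $C_*=C_*(n)$ with the following property. Let $r\ge r_0$ and $g\in\U\cap C^r$, and let $\lambda$ be sufficiently large in terms of $g_0$, $r$ and an upper bound for $\|g\|_{C^r}$. If $\lambda^2\notin\Spec(g)$, then the set of $k$ for which $H(k)$ has at least two eigenvalues in $[\lambda^2,\lambda^2+\lambda^{-3r/2}]$ has measure at least $\lambda^{-C_*}$.
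\end{theorem}

Eigenvalues are always counted with multiplicity. It matters that the exponent $3r/2$ exceeds $r$, because a random $C^r$ perturbation separates eigenvalues by about $\lambda^{-r}$. We do not know whether the exceptional set in $\U$ is empty. Our proof also says nothing about $n=2$ or about metrics far from flat.

We now outline the argument. The KAM tori of the geodesic flow carry approximate eigenfunctions, as in the work of V. Lazutkin \cite{laz} and Y. Colin de Verdi\`ere \cite{cdv}; J. Asch and A. Knauf \cite{ak} applied this idea to Bloch bands. It follows that the gaps are short. It does not follow that they are closed, since an approximate band may meet an unknown band in an avoided crossing. We limit such encounters by counting. Along a curve of quasimomenta, the points where a given energy is an eigenvalue are essentially the zeros of a trigonometric polynomial. Its degree is the number of waves that can pass through the walls of a period cell, the number of channels in the language of mesoscopic physics. The KAM tori already account for more than two thirds of the zeros. We apply this count on curves that run alongside the approximate Fermi surface, and find a point where two of its sheets cross with no interference. Near that point the eigenvalue counting function changes by two, which gives Theorem \ref{main3}.

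The last ingredient is a quantitative form of K. Uhlenbeck's generic simplicity of eigenvalues \cite{uhl}. Level spacing estimates for continuum random Schr\"odinger operators were obtained in another way by A. Dietlein and A. Elgart \cite{de}. The generic absence of exactly flat bands was recently proved by X. Fu and Z. Huang \cite{fh}.

Section 2 defines the neighborhood $\U$ and collects preliminary results. The approximate eigenfunctions are built in Section 3, and the crossings of the Fermi surface are counted in Section 4. Section 5 bounds the number of channels. Section 6 compares the two counts. Section 7 contains the level spacing estimate and the proofs of the three theorems.

\section{\textbf{Definition of the Class of Metrics and Preliminaries}}

\subsection{Definitions}
Let $Q(\xi)=g_0^{ij}\xi_i\xi_j$. Put $\rho=(\det g/\det g_0)^{1/2}$ and $dv=(2\pi)^{-n}\rho\,dx$. For functions on the cube $(0,2\pi)^n$ we write
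\[
\langle u,v\rangle=\int u\bar v\,dv,\qquad q(u,v)=\int g^{ij}\partial_iu\,\partial_j\bar v\,dv,\qquad \|u\|_{H^1}^2=q(u,u)+\|u\|^2 .
\]
The operator $H(k)$ is defined by $q$ on the functions with $u(x+2\pi m)=e^{2\pi ik\cdot m}u(x)$ for $m\in\Z^n$. Such functions have Fourier frequencies in $k+\Z^n$. The eigenvalues $E_1(k)\le E_2(k)\le\cdots$ are continuous in $k$, and $\Spec(g)$ is the union of their ranges \cite{kuch}. Let $N(E,k)$ be the number of eigenvalues below $E$. If $E\notin\Spec(g)$, then $N(E,k)$ does not depend on $k$.

For $\tau\in\R^n$ define the flux
\begin{equation}\label{flux}
F(\tau)=\frac12\int\delta(Q(\eta)-1)\,|\tau\cdot\nabla Q(\eta)|\,d\eta .
\end{equation}
For a unit vector $\tau$ this is the volume of the orthogonal projection of $\{Q\le1\}$ along $\tau$. A linear change of variables shows that $F$ is a constant multiple of $\sqrt Q$.

We choose the basis $\mathbf e_1,\dots,\mathbf e_n$ of the frequency lattice $\Z^n$ so that $\mathbf e_1$ and $\mathbf e_2$ are almost $Q$-orthogonal. This is possible because $\Z^n/\Z\mathbf e_1$ has rank at least two. It thus contains arbitrarily long primitive vectors, and each has a lift with bounded component along $\mathbf e_1$. Since $\sqrt2<1.42$, we may assume that
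\begin{equation}\label{root2}
|\tau_1|F(\mathbf e_1)+|\tau_2|F(\mathbf e_2)\le1.42\,F(\tau_1\mathbf e_1+\tau_2\mathbf e_2).
\end{equation}

The parameters are chosen in the following order. An exponent denoted by $C$ depends only on $n$ and may change from line to line. We fix $B=B(n)$ large compared with all these exponents. Then we fix a large integer $J$, and then a large $r_0$, both depending only on $n$. Finally we fix a small $\beta>0$ and then a small $\eps>0$, depending on $g_0$. We put
\[
\sigma=\lambda^{-B},\qquad a=\lambda^{-4r/5}.
\]
The constant in $O(\eps)$ depends only on $g_0$. Other implied constants, and the lower threshold for $\lambda$, may also depend on $r$, on a bound for $\|g\|_{C^r}$, and on the number of derivatives being estimated.

\begin{definition}
The class $\U$ is an open $C^{r_0}$ neighborhood of $g_0$, so small that $\rho$ and $\rho g^{ij}$ are within $\eps^2$ of $1$ and $g_0^{ij}$ in $C^{r_0}$, and that Theorem \ref{kam} below applies with our $J$ and $\eps$.
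\end{definition}

Until Section 7 we fix $r\ge r_0$ and $g\in\U\cap C^r$.

\subsection{Preliminaries}
We use J. P\"oschel's theorem that the KAM tori form a differentiable family in the sense of Whitney. We state it in terms of the generating functions of the tori, labelled by their cohomology classes.

\begin{theorem}[{\cite[Theorem A]{pos}; see also \cite{laz}}]\label{kam}
Let $\mathcal A=\{1\le Q\le2\}$. For each $J$ there is $r_1=r_1(n,J)$ such that the following holds for every $\eps>0$ and every metric $g$ sufficiently close to $g_0$ in $C^{r_1}$. There are real functions $S_0$ on $\T\times\mathcal A$ and $K$ on $\mathcal A$, and a closed set $\Omega\subset\mathcal A$, with
\[
\|S_0\|_{C^J}+\|K-Q\|_{C^J}+|\mathcal A\setminus\Omega|\le\eps
\]
and
\begin{equation}\label{eikonal}
|\xi+\partial_xS_0(x,\xi)|_g^2=K(\xi)\qquad\text{on }\T\times\Omega .
\end{equation}
\end{theorem}

We make three normalizations. First, restrict to a level set of $Q$ on which $\Omega$ has relative measure $1-O(\eps)$, and extend by homogeneity. Then $\Omega$ is a cone, and $S_0$ and $K$ have degrees one and two in $\xi$. Second, remove a further proportion $\eps$ of directions so that, with a constant $\gamma>0$ independent of $g$,
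\begin{equation}\label{dio}
|\nabla K(\xi)\cdot m|\ge\gamma|\xi||m|^{-n}\qquad(\xi\in\Omega,\ m\in\Z^n\setminus0).
\end{equation}
Third, replace $\Omega$ by the closure of its Lebesgue density points. Then a $C^l$ function that vanishes on $\Omega$ does so together with its derivatives of order at most $l$.

The next lemma locates the frequencies of an eigenfunction.

\begin{lemma}\label{tail}
Let $u$ be a normalized eigenfunction of $H(k)$ with eigenvalue $E\le\lambda^2+1$. The part of its Fourier series with frequencies outside $\mathcal E=\{Q\le(1+2\eps)\lambda^2\}$ has $H^1$ norm at most $a$.
\end{lemma}

\begin{proof}
Use the norm $\|v\|_*=\|\nabla v\|+\lambda\|v\|$. Write the form $q-E\langle\cdot,\cdot\rangle$ as $q_0+q_1+q_2$. Here $q_0$ is the corresponding form for $g_0$, and the coefficients of $q_1$ are obtained from those of the difference by a smooth Fourier cutoff to frequencies at most $\lambda^{0.9}$. With respect to $\|\cdot\|_*$ the norms of $q_1$ and $q_2$ are $O(\eps^2)$ and $O(\lambda^{-0.9r})$.

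Let $u_i$ be the part of $u$ with frequencies at distance more than $i\lambda^{0.9}$ from $\{Q\le(1+\eps)\lambda^2\}$. Testing the equation with $u_{i+1}$ gives
\[
c\eps\|u_{i+1}\|_*^2\le q_0(u_{i+1},u_{i+1})=-q_1(u_i,u_{i+1})-q_2(u,u_{i+1}),
\]
with $c=c(g_0)>0$. Hence $\|u_{i+1}\|_*\le\frac12\|u_i\|_*+O(\lambda^{1-0.9r})$. Iterating $\lfloor\lambda^{0.05}\rfloor$ times proves the lemma.
\end{proof}

We also need a fact about polynomials.

\begin{lemma}\label{poly}
Let $d$ be large and let $P,R$ be real polynomials of degree less than $d$. Suppose that
\[
|P(s)/R(s)-s|\le d^{-6}
\]
on $[-1,1]$ outside a set of measure $d^{-2}/2$. Then $P$ has a zero in the disc $|s|\le d^4$. If it has only one, counted with multiplicity, then $R$ has no zero in $[-1,1]$.
\end{lemma}

\begin{proof}
Suppose $P$ has $e\le1$ zeros in the disc. After multiplying $P$ and $R$ by the same constant, we have $P=(s-s_0)^e(1+O(d^{-3}))$ on $[-1,1]$, with $s_0$ real. Outside the exceptional set and the interval $|s|\le d^{-3}$ we also have $P=sR\,(1+O(d^{-3}))$. Therefore the polynomial $p=sR-(s-s_0)^e$ satisfies
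\[
p(s)=O\big(d^{-3}(1+|s_0|)^e\big)
\]
on $[-1,1]$ outside a set of measure $d^{-2}$. By the Remez inequality \cite[Section 5.1]{be}, such a bound for a polynomial of degree at most $d$ extends to all of $[-1,1]$ at the cost of an absolute constant. Taking $s=0$ shows that $e=1$ and $s_0=O(d^{-3})$. Markov's inequality $\sup|p'|\le d^2\sup|p|$ now gives $R-1=(p(s)-p(0))/s=O(d^{-1})$ on $[-1,1]$.
\end{proof}

\section{\textbf{The Approximate Eigenfunctions}}

We need approximate eigenfunctions with error $a$, which uses most of the regularity of $g$. The WKB method loses too many derivatives for this. We therefore use it only to a fixed order, and finish by perturbation theory. Put $\theta=1/100$.

\begin{lemma}\label{wkb}
For large $\lambda$ there are smooth functions $S,A$ on $\T\times\R^n$ and $\mu$ on $\R^n$, with $S$ and $\mu$ real, that have the following properties.
\begin{enumerate}
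\item As functions of $(x,\xi/\lambda)$, each of $\lambda^{-1}S$, $A-1$ and $\lambda^{-2}(\mu-Q)$ is supported in a fixed compact set and is $O(\eps)$ in $C^{n+5}$. Their derivatives of order $n+5+i$ are $O(\lambda^{\theta i})$.
\item If $|\mu(\xi)-\lambda^2|\le\lambda^2/10$ and $\dist(\xi,\Omega)\le3\lambda^{0.9}$, then
\[
e_\xi(x)=A(x,\xi)\,e^{i(\xi\cdot x+S(x,\xi))}
\]
satisfies $\|(H-\mu(\xi))e_\xi\|\le\sigma^3\lambda^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the construction of \cite{cdv,laz}, followed by smoothing. With $\phi=\xi\cdot x+S_0$ and $\mathcal L=2\nabla_g\phi\cdot\nabla+\Delta_g\phi$ we have
\begin{equation}\label{conj}
e^{-i\phi}(H-\mu)(Ae^{i\phi})=(|d\phi|_g^2-\mu)A-i\mathcal LA+HA .
\end{equation}
For each $\xi\ne0$ use the coordinates $y=x+\partial_\xi S_0$ on $\T$, and let $A_0=(\rho^{-1}\det\partial_xy)^{1/2}$. Differentiating \eqref{eikonal} in $\xi$ shows that, for $\xi\in\Omega$, the vector field $2\nabla_g\phi$ equals $\nabla K(\xi)\cdot\partial_y$. It preserves $dy$, which is a constant multiple of $A_0^2\,dv$. Hence
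\[
\mathcal L(A_0w)=A_0\,\nabla K(\xi)\cdot\partial_yw\qquad(\xi\in\Omega).
\]

Fix a large integer $l$. Take $A=A_0+\dots+A_l$ and $\mu=K+\mu_0+\dots+\mu_{l-1}$, where $A_j$ and $\mu_j$ are homogeneous of degree $-j$ in $\xi$. The transport equations are
\begin{equation}\label{transport}
i\mathcal LA_{j+1}=HA_j-\sum_{h=0}^j\mu_hA_{j-h}.
\end{equation}
Choose $\mu_j$ so that the right side, divided by $A_0$, has mean zero in $y$. Then solve for $A_{j+1}/A_0$ by Fourier series in $y$. In doing so, multiply each factor $(\nabla K\cdot m)^{-1}$ by a smooth function of $|m|^n\,\nabla K\cdot m/(\gamma|\xi|)$ that vanishes near $0$ and equals $1$ outside $(-1,1)$. This defines $A_{j+1}$ for all $\xi\ne0$, and \eqref{transport} holds on $\T\times\Omega$ by \eqref{dio}.

The $\xi$-derivatives of these multipliers grow polynomially in $m$. So if $J$ and $r_0$ are large in terms of $l$, all the $A_j$ and $\mu_j$ are bounded in $C^{l+2}$ on a fixed annulus. The defects in \eqref{eikonal}, in $\mathcal LA_0=0$ and in \eqref{transport} vanish on $\T\times\Omega$, and therefore vanish there to order $l$. Thus \eqref{conj} is $O(\lambda^{2-l/10})$ when $|\xi|\approx\lambda$ and $\dist(\xi,\Omega)\le3\lambda^{0.9}$. Since $H$ is symmetric, $\operatorname{Im}\mu$ obeys the same bound there, and we replace $\mu$ by its real part.

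Now multiply $S_0$, $A-1$ and $\mu-Q$ by a cutoff function of $Q(\xi)/\lambda^2$ that equals $1$ on $[\frac12,2]$ and is supported in $[\frac14,4]$. Mollify in $(x,\xi/\lambda)$ at scale $\lambda^{-\theta}$, with a compactly supported kernel whose moments of orders $1,\dots,l+2$ vanish. This gives (1). In the region of (2) it changes the right side of \eqref{conj} by $O(\lambda^{2-\theta l})$. So (2) holds if $l$ is large in terms of $B$.
\end{proof}

\begin{proposition}\label{quasi}
Suppose that $\mu(\xi_0)=\lambda^2$, that $\dist(\xi_0,\Omega)\le\lambda^{0.9}$, and that
\[
|\mu(\xi_0+m)-\lambda^2|\ge\lambda^{-6n}\qquad(m\in\Z^n,\ 0<|m|\le\lambda^{0.9}).
\]
For $|\xi-\xi_0|\le\lambda^{-6n-2}$ there are a function $u_\xi$ in the domain of $H(\xi)$ and a real number $\tilde\mu(\xi)$ such that
\[
\tfrac12\le\|u_\xi\|\le2,\qquad\|(H-\tilde\mu(\xi))u_\xi\|\le a,\qquad|\tilde\mu(\xi)-\mu(\xi)|\le\sigma^3 .
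\]
Moreover $u_\xi$ is smooth in $\xi$, and $\|\partial_\xi^\alpha u_\xi\|_{H^1}\lesssim\lambda^{C(|\alpha|+1)}$ for all $\alpha$.
\end{proposition}

\begin{proof}
Abbreviate $e_m=e_{\xi+m}$ and $\mu_m=\mu(\xi+m)$. Consider the matrices
\[
G_{m'm}=\langle e_m,e_{m'}\rangle,\qquad W_{m'm}=\langle(H-\mu_m)e_m,e_{m'}\rangle ,
\]
where $m,m'\in\Z^n$ and, in the case of $W$, also $|m|\le\lambda^{0.9}$.

Let $h=m-m'\ne0$. The phase in these integrals is $h\cdot x+\Psi(x)$, with $\Psi=S(\cdot,\xi+m)-S(\cdot,\xi+m')$. By Lemma \ref{wkb}, $\Psi$ is $O(\eps|h|)$ in $C^{n+4}$, and each further derivative costs $\lambda^\theta$. The phase has no critical points, and $r-1$ integrations by parts give
\begin{equation}\label{far}
|G_{m'm}|+\lambda^{-2}|W_{m'm}|\lesssim(\lambda^\theta/|h|)^{r-1}.
\end{equation}
For all $m,m'$ we also have
\begin{equation}\label{near}
|(G-I)_{m'm}|=O(\eps)(1+|h|)^{-n-1},\qquad|W_{m'm}|\le2\sigma^3\lambda^{-n}.
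\end{equation}
The second bound is Lemma \ref{wkb}(2). For the first, note that the amplitude is $1+O(\eps)$ in $C^{n+2}$. In the contribution of the constant $1$, write $e^{i\Psi}=1+\int_0^1i\Psi e^{it\Psi}dt$. Then integrate by parts $n+2$ times.

In particular $G$ is close to the identity on $\ell^2$. The map $e^{i(\xi+m)\cdot x}\mapsto e_m$ is therefore injective on $L^2$. It differs from the identity by an operator of finite rank, so it is invertible. Thus the $e_m$ form a Riesz basis, and for coefficients $c$ supported in $|m|\le\lambda^{0.9}$ we have
\begin{equation}\label{expand}
H\sum_m c_me_m=\sum_m\big(\mu_mc_m+(G^{-1}Wc)_m\big)e_m .
\end{equation}

Give sequences the norm $\|wc\|_{\ell^2}$, where $w(m)=(1+|m|/\lambda^{2\theta})^{r-n-2}$. Note that $w(m')\le w(m)w(h)$. Apply Schur's test, using \eqref{near} when $|h|\le\lambda^{3\theta/2}$, where $w(h)\le2$, and using \eqref{far} otherwise. The second range contributes $O(\lambda^{2+3\theta n/2-\theta(r-1)/2})$. So in the weighted norm, and also in the unweighted one,
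\[
\|G-I\|\le\tfrac12,\qquad\|G^{-1}W\|=o(\sigma^3).
\]

Let $\Pi$ be the restriction to $|m|\le\lambda^{0.9}$. The entry $\mu_0$ is at distance at least $\lambda^{-6n}/2$ from the other $\mu_m$ in this range. Hence the finite matrix $\operatorname{diag}(\mu_m)+\Pi G^{-1}W$ has a simple eigenvalue $\tilde\mu=\mu_0+o(\sigma^3)$. It has an eigenvector $c$ with $c_0=1$ whose other entries have weighted norm $o(1)$. Put $u_\xi=\sum c_me_m$. By \eqref{expand}, $(H-\tilde\mu)u_\xi$ has the coefficients $(1-\Pi)G^{-1}Wc$. Since $w(m)\ge\lambda^{0.88(r-n-2)}$ for $|m|>\lambda^{0.9}$, its norm is $o(a)$. By symmetry of $H$ we may replace $\tilde\mu$ by its real part.

Finally, $e^{-i\xi\cdot x}e_m$ depends on $\xi$ for only $O(\lambda^n)$ indices $m$. So the $\xi$-derivatives of order $|\alpha|$ of $G$, $G^{-1}$ and $W$ are $O(\lambda^{C(|\alpha|+1)})$ on $\ell^2$. The reduced resolvent of the finite matrix at its simple eigenvalue is $O(\lambda^{6n})$. Differentiating the eigenvalue equation repeatedly gives the last assertion.
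\end{proof}

\section{\textbf{Crossings of the Fermi Surface}}

The approximate Fermi surface is the convex hypersurface $\Sigma=\{\mu=\lambda^2\}$. Write $\xi=(\xi_1,\xi_2,\xi'')$. For $\kappa\in\R^{n-2}/\Z^{n-2}$ let
\[
\Sigma_\kappa=\{\xi\in\Sigma:\ \xi''\equiv\kappa\}.
\]
This is a finite union of plane curves, and we let $\Len(\Sigma_\kappa)$ be their total length in the norm $F$. Put
\[
T(\xi)=(-\partial_2\mu(\xi),\partial_1\mu(\xi),0),\qquad\J(\xi,\eta)=T(\xi)\cdot\nabla\mu(\eta).
\]

\begin{definition}\label{crossing}
A crossing over $\kappa$ is an ordered pair $(\xi,\eta)$ of points of $\Sigma_\kappa$ with $\eta-\xi\in\Z^n$, such that
\begin{enumerate}
\item[(a)] $|\J(\xi,\eta)|\ge\beta\lambda^2$;
\item[(b)] $\xi$ and $\eta$ are within $\lambda^{0.9}$ of $\Omega$;
\item[(c)] $|\mu(\zeta)-\lambda^2|\ge\lambda^{-6n}$ for every $\zeta\in\xi+\Z^n$ other than $\xi$ and $\eta$.
\end{enumerate}
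We denote the number of crossings over $\kappa$ by $\mathcal N_\kappa$.
\end{definition}

The reverse of a crossing is a crossing. By (a) we have $|\xi-\eta|\gtrsim\lambda$, so Proposition \ref{quasi} applies at both points. Let $m=\eta-\xi$. In the plane $\{k''=\xi''\}$ the map
\begin{equation}\label{coords}
k\longmapsto(y_1,y_2)=\big(\mu(k)-\lambda^2,\ \mu(k+m)-\lambda^2\big)
\end{equation}
has Jacobian $\J$. By (a) it is a coordinate system on a disc of radius $\gtrsim\lambda$ about $\xi$. Together with (c), this shows that the first entries of distinct crossings are at least $\lambda^{-6n-2}$ apart.

\begin{proposition}\label{count}
For all $\kappa$ in a set of measure $\gtrsim1$ we have
\[
1.98\,\lambda^{n-1}\Len(\Sigma_\kappa)<\mathcal N_\kappa\lesssim\lambda^{2n-2}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal N'_\kappa$ count the pairs that satisfy (a) and (b). There are $O(\lambda^{n-2})$ planes and $O(\lambda^n)$ vectors $m$ to consider. Each choice gives $O(1)$ pairs, by \eqref{coords}. Hence $\mathcal N'_\kappa\lesssim\lambda^{2n-2}$.

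Take a smooth function $0\le\chi(\xi,\eta)\le1$ with gradient $O(\lambda^{-0.9})$, supported where (a) and (b) hold, and equal to $1$ where $|\J|\ge2\beta\lambda^2$ and $\xi,\eta\in\Omega\cap\Sigma$. For $m\in\R^n$ put
\[
I(m)=\int\delta(\mu(\xi)-\lambda^2)\,\delta(\mu(\xi+m)-\lambda^2)\,(\chi|\J|)(\xi,\xi+m)\,d\xi .
\]
Then $\int\mathcal N'_\kappa\,d\kappa\ge\sum_{m\in\Z^n}I(m)$. The two hypersurfaces are uniformly transversal on the support of $\chi$, so $|\nabla I|\lesssim\lambda^{n-2-0.9}$. The sum therefore differs by $o(\lambda^{2n-2})$ from
\[
\int I(m)\,dm=\iint\delta(\mu(\xi)-\lambda^2)\,\delta(\mu(\eta)-\lambda^2)\,\chi\,|T(\xi)\cdot\nabla\mu(\eta)|\,d\eta\,d\xi .
\]
Replace $\chi$ by $1$ and $\mu(\eta)$ by $Q(\eta)$. The relative error tends to zero with $\beta$ and $\eps$. By \eqref{flux} and the coarea formula, the result is
\[
2\lambda^{n-1}\int\delta(\mu(\xi)-\lambda^2)F(T(\xi))\,d\xi=2\lambda^{n-1}\int\Len(\Sigma_\kappa)\,d\kappa\approx\lambda^{2n-2}.
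\]
So the integral of $\mathcal N'_\kappa-1.98\lambda^{n-1}\Len(\Sigma_\kappa)$ is $\gtrsim\lambda^{2n-2}$. By the upper bound on $\mathcal N'_\kappa$, this function is positive on a set of measure $\gtrsim1$.

It remains to show that, outside a set of $\kappa$ of measure $o(1)$, every pair satisfying (a) also satisfies (c). Suppose (c) fails for $(\xi,\xi+m)$ at $\zeta=\xi+m'$. Then $|m|,|m'|\lesssim\lambda$. After reversing the pair if necessary, $0<|m'|\le|m'-m|$. Put
\[
p=\xi/\lambda,\qquad\bar m=m/\lambda,\qquad m'/\lambda=t\omega\quad(|\omega|=1,\ t>0).
\]
The function $\varphi(p)=(\mu(\xi+m')-\mu(\xi))/(\lambda|m'|)$ is an average of first derivatives of $\lambda^{-2}\mu(\lambda p)$. So it is within $O(\eps)$ in $C^3$ of the affine function
\[
\varphi_0(p)=2Q(p,\omega)+tQ(\omega).
\]
We restrict $\varphi$ to the manifold $\{\mu(\lambda p)=\mu(\lambda p+m)=\lambda^2\}$. Near the points satisfying (a), this manifold is covered by boundedly many graphs over balls in the variable $p''$.

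We claim that $|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|\gtrsim1$ on these graphs, if $\eps$ is small in terms of $\beta$. By compactness it suffices to treat $\mu=Q$, allowing $t=0$. The manifold is then an ellipsoid of dimension $n-2\ge1$ that spans the hyperplane $2Q(p,\bar m)+Q(\bar m)=0$. If the $2$-jet of $\varphi_0$ along this ellipsoid vanishes at a point, then $\varphi_0$ vanishes on the whole hyperplane. This forces $t\omega=\bar m\ne0$, which contradicts $|t\omega|\le|t\omega-\bar m|$. The claim follows.

Thus on each ball of a small fixed radius, either $\varphi$ or one of its first or second directional derivatives stays away from zero. The set of $p''$ with $|\varphi|\le\lambda^{-6n}$ then has measure $O(\lambda^{-3n})$. Returning to $\xi''$ multiplies this by $\lambda^{n-2}$, and there are $O(\lambda^{2n})$ pairs $(m,m')$. So the excluded $\kappa$ have measure $O(\lambda^{-2})$.
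\end{proof}

\section{\textbf{Contribution of the Cell Walls}}

Fix $\kappa$. For $k''\equiv\kappa$, the operator $H(k)$ depends on $k$ only through the factors $z_j=e^{2\pi ik_j}$, $j=1,2$, in the boundary conditions on the cube. We construct a finite dimensional model in which few basis vectors depend on these factors.

\begin{proposition}\label{model}
There are a space $\V$ of smooth functions on the cube, of dimension at most $\lambda^C$, and linear maps $\iota_z:\V\to H^1$ for $z\in\mathbb C^2$, affine in each $z_j$, with the following properties.
\begin{enumerate}
\item For $|z_1|,|z_2|\le2$ we have $\lambda^{-C}\|v\|\le\|\iota_zv\|\le\|\iota_zv\|_{H^1}\le\lambda^C\|v\|$.
\item $\V$ has a basis in which the number of vectors $v$ with $\iota_zv$ depending on $z_j$ is at most $\nu_j=(1+O(\eps))F(\mathbf e_j)\lambda^{n-1}$.
\item Let $k''\equiv\kappa$ and $z_j=e^{2\pi ik_j}$. Then $\iota_z\V$ lies in the form domain of $H(k)$. Every unit vector in the spectral subspace of $H(k)$ for $[0,\lambda^2+1]$ is within $\lambda^Ca$ of $\iota_z\V$ in $H^1$.
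\item For such $k$, the eigenvalues $\hat E_i$ of $q$ on $\iota_z\V$ satisfy $\hat E_i\ge E_i(k)$. If $E_i(k)\le\lambda^2+1$, then also $\hat E_i\le E_i(k)+\lambda^Ca^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\zeta\equiv\kappa$ run over the $O(\lambda^{n-2})$ points for which the section $\mathcal E\cap\{\xi''=\zeta\}$ is not empty. Let $I_j(\zeta)$ be the projection of this section to the $\xi_j$-axis.

For $\xi_j\in I_j(\zeta)$, multiply the function $e^{i\xi_jx}$ of one variable by a fixed cutoff equal to $1$ on $[0,2\pi]$, and expand it in a Fourier series of period $2\pi(1+\eps)$. Frequencies at distance more than $\lambda^{1/2}$ from $I_j(\zeta)$ contribute $O(\lambda^{-\infty})$. Replace the remaining exponentials by their Taylor polynomials of degree $\lfloor\lambda^2\rfloor$. Subtract a multiple of $x$ from each, so that it takes equal values at $0$ and $2\pi$. Let $Y_j(\zeta)$ be the span of these polynomials and the constants. Then
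\[
\dim Y_j(\zeta)\le(1+\eps)|I_j(\zeta)|+O(\lambda^{1/2}).
\]
Consider the map
\begin{equation}\label{twist}
p(x)\longmapsto p(x)+(z_j-1)\,p(0)\,x/2\pi .
\end{equation}
It takes $Y_j(\zeta)$ to polynomials whose value at $2\pi$ is $z_j$ times their value at $0$. If $z_j=e^{2\pi i\xi_j}$, comparison of boundary values shows that the image approximates $e^{i\xi_jx}$ in $C^1[0,2\pi]$ to within $O(\lambda^{-\infty})$. Define
\[
\V=\bigoplus_\zeta Y_1(\zeta)\otimes Y_2(\zeta)\otimes e^{i\zeta\cdot x''},
\]
and let $\iota_z$ act by \eqref{twist} in each of $x_1$ and $x_2$.

The inverse of \eqref{twist} has the same form, with $2-z_j$ in place of $z_j$. So (1) follows from Markov's inequality, which bounds the $C^1$ norm of a polynomial of degree at most $\lambda^2$ by $\lambda^C$ times its $L^2$ norm.

Give $Y_j(\zeta)$ a basis that consists of $1$ and of polynomials vanishing at $0$. Only the first is moved by \eqref{twist}. The number of product vectors that depend on $z_1$ is thus $\sum_\zeta\dim Y_2(\zeta)$. Now $\sum_\zeta|I_2(\zeta)|$ is a Riemann sum for the volume of the projection of $\mathcal E$ along $\mathbf e_1$. The same holds with the indices exchanged, and (2) follows.

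Property (3) follows from Lemma \ref{tail} and the approximation of exponentials, since only $O(\lambda^n)$ eigenfunctions and frequencies are involved.

Property (4) is the usual quadratic bound for Ritz values \cite{ko}, and we recall the proof. The lower bound is the min-max principle. The operator $Z=(H(k)+1)^{-1}$ is self-adjoint for the $H^1$ inner product. Let $\Pi$ be the $H^1$-orthogonal projection onto $\iota_z\V$. The numbers $(\hat E_i+1)^{-1}$ are the nonzero eigenvalues of $\Pi Z\Pi$, and hence of $Z^{1/2}\Pi Z^{1/2}$. By (3), the form of the latter operator is at least $(1-\lambda^Ca^2)/(E_i(k)+1)$ on the span of the first $i$ eigenfunctions. This gives the upper bound.
\end{proof}

\section{\textbf{Jumps of the Counting Function}}

Fix $\kappa$ as in Proposition \ref{count}, and fix $\sigma_1,\sigma_2\in[\sigma,2\sigma]$. For a crossing $c=(\xi,\eta)$ let $k_c(y_1,y_2)$ be the point near $\xi$ with the coordinates \eqref{coords}. As $y_2$ passes from positive to negative values, the approximate eigenvalue attached to $\eta$ moves below $\lambda^2$. We show that for most crossings the true counting function records this exactly.

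\begin{proposition}\label{jump}
Let $|y|\le2\sigma$. For all $E\in(\lambda^2,\lambda^2+\lambda^{-3r/2})$ outside a subset of relative measure $1/3$, more than half of the crossings $c$ over $\kappa$ satisfy
\begin{equation}\label{good}
N(E,k_c(y,-\sigma_i))=N(E,k_c(y,\sigma_i))+1\qquad(i=1,2).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a determinant with few zeros.}
In each plane $\{k''=\xi''\}$ that contains the first entry of a crossing, take the curve $\{\mu=\lambda^2+y\}$. By Definition \ref{crossing}(a) and the uniform convexity of $\mu$, it has length $\approx\lambda$ and curvature $\approx\lambda^{-1}$. The total $F$-length of these curves is at most $(1+o(1))\Len(\Sigma_\kappa)$. Divide them into arcs of length $\ell\approx\lambda^{1/2}$.

Consider one arc, with arclength parametrization $k(t)$ and initial tangent $\tau$, and let $z_j(t)=e^{2\pi ik_j(t)}$. Take a cutoff $\chi(t)$ on the scale $\eps\ell$ that equals $1$ within distance $1$ of the arc and is supported in an interval of length $L=(1+\eps)\ell$. By Lemma \ref{wkb}(1), the $l$-th derivative of $\chi(t)z_j(t)e^{-2\pi i\tau_jt}$ is $O(\lambda^{-l/3})$. Expand $\chi z_j$ in the exponentials $e^{2\pi i\omega t}$, $\omega\in L^{-1}\Z$, and keep the terms with $|\omega-\tau_j|\le\lambda^{-1/4}$. This gives trigonometric polynomials $\tilde z_j$, with $\tilde z_j=z_j+O(\lambda^{-\infty})$ where $\chi=1$.

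Define Hermitian forms on $\V$ by
\[
q_t(v,w)=q(\iota_{\tilde z(t)}v,\iota_{\tilde z(t)}w),\qquad\langle v,w\rangle_t=\langle\iota_{\tilde z(t)}v,\iota_{\tilde z(t)}w\rangle .
\]
Let $\mathsf A(t)$ be the matrix of $q_t-E\langle\cdot,\cdot\rangle_t$ in the basis of Proposition \ref{model}(2), and let $D(t)=\det\mathsf A(t)$. As a polynomial, $D$ has degree at most $\nu_j$ in $\tilde z_j$ and at most $\nu_j$ in its conjugate. The frequencies of these two functions are near $\tau_j$ and $-\tau_j$. So the frequencies of $D$ are bounded in modulus by $\sum_j\nu_j(|\tau_j|+2\lambda^{-1/4})$. Unless $D\equiv0$, the number of its complex zeros modulo $L$ is at most $2L$ times this bound. Sum over the arcs with $D\not\equiv0$, and use \eqref{root2} and Proposition \ref{count}. The total number of zeros is at most
\begin{equation}\label{zeros}
2\,(1.42+O(\eps))\,\lambda^{n-1}\Len(\Sigma_\kappa)\le1.45\,\mathcal N_\kappa .
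\end{equation}

\emph{Step 2: the approximate eigenfunction in the model.}
Let $c=(\xi,\xi+m)$ be a crossing. Assign it to an arc that contains $k_c(y,0)$, say at the parameter $t_c$. We work on the interval $|t-t_c|\le\sigma$, with the variable
\[
s=\frac{\tan(\pi(t-t_c)/L)}{\tan(\pi\sigma/L)}\in[-1,1].
\]
On this interval
\begin{equation}\label{linear}
y_2(t)=\mu(k(t)+m)-\lambda^2=\alpha\sigma\,(s+O(\sigma)),\qquad|\alpha|\approx\lambda .
\end{equation}
So the interval contains the four points $k_c(y,\pm\sigma_i)$, which we call the marked points.

Let $u(t)=u_{k(t)+m}$ and $\tilde\mu(t)=\tilde\mu(k(t)+m)$ be given by Proposition \ref{quasi}. The spectral component of $u(t)$ above $\lambda^2+1$ has $H^1$ norm $O(\lambda a)$. By Proposition \ref{model}(3), $u(t)$ is therefore within $\lambda^Ca$ of its $H^1$ projection $\iota_{z(t)}v_0(t)$ onto $\iota_{z(t)}\V$. The vector $v_0(t)$ solves a linear system whose matrix and inverse matrix are bounded by $\lambda^C$. Differentiating this system gives $\|\partial_t^lv_0\|\lesssim\lambda^{C(l+1)}$.

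Let $v$ be the Taylor polynomial of $v_0$ in $s$, of degree $r$. Since $B$ is large, $\|v-v_0\|\le a$ for $|s|\le1$. Replacing $z$ by $\tilde z$ costs only $O(\lambda^{-\infty})$, and we obtain
\begin{equation}\label{residual}
|q_t(v,w)-\tilde\mu(t)\langle v,w\rangle_t|\le\lambda^Ca\,\|w\|_t\qquad(w\in\V).
\end{equation}
Also $\|v\|_t\approx1$, and $\|v\|_t$ varies by $O(\lambda^C\sigma)$ on the interval. Note that $v$ does not depend on $E$.

Let $v^\perp$ be the orthogonal complement of $v$ for $\langle\cdot,\cdot\rangle_t$. Let $\mathsf b$ be the column vector obtained by applying the matrix of $\langle\cdot,\cdot\rangle_t$ to $v$, and put
\[
D^\perp(t)=-\det\begin{pmatrix}\mathsf A&\mathsf b\\ \mathsf b^*&0\end{pmatrix}.
\]
Then $D^\perp(t)\ne0$ exactly when $E$ is not an eigenvalue of $q_t$ on $v^\perp$. In that case let $\mathfrak s(t)$ be the Schur complement of $q_t-E\langle\cdot,\cdot\rangle_t$ at $v$, that is, the critical value of this form on $v+v^\perp$. Block elimination gives
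\begin{equation}\label{schur}
D/D^\perp=\mathfrak s/\|v\|_t^4,\qquad\hat N(t)=N^\perp(t)+\mathbf 1_{\{\mathfrak s(t)<0\}} .
\end{equation}
Here $\hat N$ and $N^\perp$ count the eigenvalues of $q_t$ below $E$ on $\V$ and on $v^\perp$. After multiplication by a common power of $1+\tan^2(\pi(t-t_c)/L)$, both $D$ and $D^\perp$ become real polynomials in $s$. Their degrees are less than a number $d=\lambda^C$, which we now fix.

\emph{Step 3: the choice of $E$.}
Call $E$ regular at $s$ if it is at distance at least $\lambda^{-1.55r}$ from the eigenvalues of $q_t$ on $v^\perp$. For fixed $c$ and $s$, this fails for a proportion at most $\lambda^{C-r/20}$ of the interval $(\lambda^2,\lambda^2+\lambda^{-3r/2})$. There are at most $\lambda^C$ crossings. By Fubini's theorem and Chebyshev's inequality, for all $E$ outside a subset of relative measure $1/3$, every crossing has these three properties:
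\begin{enumerate}
\item[(i)] $E$ is regular for all $s\in[-1,1]$ outside a set of measure $d^{-2}/2$;
\item[(ii)] $E$ is regular at the marked points;
\item[(iii)] at the marked points, $E$ is at distance at least $\lambda^{-1.55r}$ from the eigenvalues of $H(k)$.
\end{enumerate}
Fix such an $E$. Since $a^2=\lambda^{-1.6r}$, property (iii) and Proposition \ref{model}(4) give
\begin{equation}\label{agree}
\hat N(t)=N(E,k(t))\qquad\text{at the marked points.}
\end{equation}

By \eqref{residual}, the coupling between $v$ and $v^\perp$ is at most $\lambda^Ca$. It enters the Schur complement quadratically. So wherever $E$ is regular,
\begin{equation}\label{value}
\mathfrak s=(\tilde\mu-E)\|v\|_t^2+O(\lambda^Ca+\lambda^Ca^2\lambda^{1.55r})=y_2(t)\|v\|_t^2+O(\sigma^3).
\end{equation}
With \eqref{linear} and \eqref{schur}, this shows that at such points
\[
D/D^\perp=\alpha'\,(s+O(\lambda^C\sigma))
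\]
for a constant $\alpha'\ne0$. In particular $D\not\equiv0$ on every arc to which a crossing is assigned.

\emph{Step 4: comparison of the two counts.}
Since $B$ is large, the error $O(\lambda^C\sigma)$ is less than $d^{-6}$, and $2\sigma d^4<\lambda^{-6n-3}$. By (i), Lemma \ref{poly} applies to the polynomials obtained from $D$ and $\alpha'D^\perp$. Hence $D$ has a zero in the complex disc $|t-t_c|\le\lambda^{-6n-3}$. The discs of different crossings on one arc are disjoint modulo $L$. By \eqref{zeros}, at most $0.45\,\mathcal N_\kappa$ discs contain more than one zero.

For each of the other crossings, Lemma \ref{poly} shows that $D^\perp$ has no zero with $s\in[-1,1]$. So $N^\perp$ is constant on that interval. By (ii) and \eqref{value}, $\mathfrak s$ has the sign of $y_2$ at the marked points. Now \eqref{good} follows from \eqref{schur} and \eqref{agree}.
\end{proof}

\section{\textbf{Proof of Main Theorems}}

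We begin with the deterministic theorem.

\begin{proof}(\textbf{Theorem \ref{main3}})
Take $\kappa$ as in Proposition \ref{count}, and $\sigma_1,\sigma_2\in[\sigma,2\sigma]$. Apply Proposition \ref{jump} with $y=\sigma_1$ and with $y=-\sigma_2$, and choose an $E$ that is allowed in both cases. Reversal is a bijection of the set of crossings. So there is a crossing $c$ that satisfies \eqref{good} for $y=\sigma_1$ and whose reverse $\bar c$ satisfies it for $y=-\sigma_2$. Since $k_{\bar c}(y_2,y_1)\equiv k_c(y_1,y_2)$ modulo $\Z^n$, we get
\[
N(E,k_c(-\sigma_1,-\sigma_2))=N(E,k_c(\sigma_1,-\sigma_2))+1=N(E,k_c(\sigma_1,\sigma_2))+2 .
\]
As $\lambda^2\notin\Spec(g)$, the number $j=N(\lambda^2,k)$ does not depend on $k$, and the right side is at least $j+2$. Therefore $k_c(-\sigma_1,-\sigma_2)$ belongs to the closed set $\mathcal D$ of quasimomenta with at least two eigenvalues in $[\lambda^2,\lambda^2+\lambda^{-3r/2}]$.

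Now consider the maps
\[
k\longmapsto\big(\lambda^2-\mu(k),\ \lambda^2-\mu(k+m),\ k''\bmod\Z^{n-2}\big),\qquad|m|\lesssim\lambda,
\]
on the part of $\mathcal D+\Z^n$ where $|k|\lesssim\lambda$. Their images cover all of our triples $(\sigma_1,\sigma_2,\kappa)$, which form a set of measure $\gtrsim\sigma^2$. There are $O(\lambda^n)$ maps, each has Jacobian $O(\lambda^2)$, and their domain has measure $O(\lambda^n|\mathcal D|)$. Hence $|\mathcal D|\gtrsim\sigma^2\lambda^{-2n-2}$, and we may take $C_*=2B+2n+3$.
\end{proof}

Next we show that close eigenvalues are unlikely. Fix $c_1=c_1(g_0)$ such that $1+|\xi-\xi'|\le c_1\lambda$ for all $\xi,\xi'\in\mathcal E$ and $\lambda\ge1$.

\begin{proposition}\label{spacing}
Let $g$ be a $C^{r_0}$ metric and let $f$ be given by \eqref{random}, with $\sum b_\psi|\psi|^{r_0}<\infty$. Fix $k$, a large $\lambda$, and $0<\vartheta\le\lambda^{-n}$. Consider the event that $e^{2f}g\in\U$ and that its fibre $H(k)$ has two eigenvalues in $[\lambda^2/4,\lambda^2+1]$ at distance at most $\vartheta$. Its probability is at most
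\[
\lambda^C\vartheta\,/\min\{b_\psi:\ |\psi|\le c_1\lambda\}.
\]
The threshold for $\lambda$ depends only on $g_0$.
\end{proposition}

\begin{proof}
Let $g'$ be a metric and $g_s=e^{2s\psi}g'$. Multiplication by $e^{ns\psi/2}$ is unitary from $L^2(g_s)$ to $L^2(g')$. It takes the form of $H(k)$ to
\[
q^s(w,w)=\int e^{-2s\psi}\,\big|dw-\tfrac{ns}2w\,d\psi\big|_{g'}^2\,dv_{g'} .
\]
Let $u,v$ be eigenfunctions for $g_s$, with eigenvalues $E_u,E_v$. By the product rule for $\Delta(u\bar v)$, the derivative $\partial_sq^s$, evaluated on their images, is
\begin{equation}\label{variation}
V_\psi(u,v)=-\frac{n-2}2\int\langle d\psi,d(u\bar v)\rangle\,dv-(E_u+E_v)\int\psi\,u\bar v\,dv .
\end{equation}
The bilinear pairing and the volume here are those of $g_s$.

\emph{Some $\psi$ splits the pair.} On the event in question, two consecutive eigenvalues $E_j,E_{j+1}$, with $j\lesssim\lambda^n$, lie in $[\lambda^2/4,\lambda^2+1]$ and differ by at most $\vartheta$. Let $u,v$ be orthonormal eigenfunctions for them. We claim that
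\begin{equation}\label{split}
|V_\psi(u,u)-V_\psi(v,v)|+|V_\psi(u,v)|\ge\lambda^{-n}
\end{equation}
for some $\psi$ with $|\psi|\le c_1\lambda$.

Let $u_1,v_1$ be the Fourier truncations of $u,v$ to $\mathcal E$. The three functions
\[
|u_1|^2-|v_1|^2,\qquad2\operatorname{Re}u_1\bar v_1,\qquad2\operatorname{Im}u_1\bar v_1
\]
are periodic, and their squares add up to $(|u_1|^2+|v_1|^2)^2$. So one of them, say $\Phi$, has $\|\Phi\|\gtrsim1$. It is a combination, with bounded coefficients, of the $O(\lambda^n)$ functions $\psi$ with $|\psi|\le c_1\lambda$. The linear functional
\[
\psi\longmapsto\frac{n-2}2\int\langle d\psi,d\Phi\rangle\,dv+2E_j\int\psi\Phi\,dv
\]
is $\gtrsim\lambda^2$ at $\Phi$. Hence it has modulus $\gtrsim\lambda^{2-n}$ at one of these $\psi$. By Lemma \ref{tail} with $r=r_0$, passing from this functional to \eqref{variation} costs $O(\vartheta+\lambda^{C-4r_0/5})$. This proves \eqref{split}.

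\emph{One parameter.} There are $O(\lambda^{2n})$ pairs $(j,\psi)$. Fix one of them, and freeze all coefficients of $f$ except $s=b_\psi X_\psi$, whose density is at most $1/b_\psi$. Put $h(s)=E_{j+1}(s)-E_j(s)$. It suffices to show that the set of $s\in[-1,1]$ where $h\le\vartheta$ and \eqref{split} holds has measure at most $\lambda^C\vartheta$. We may assume that some $g_s$ lies in $\U$. Then all the $g_s$ are uniformly equivalent to $g_0$, and $E_{j+1}(s)\lesssim\lambda^2$.

By analytic perturbation theory \cite[Chapter VII]{kato}, $E_1,\dots,E_{j+1}$ are analytic and of locally constant multiplicity outside a finite set of $s$. At the remaining points $V_\psi$ is scalar on each of their eigenspaces. Thus $h'=V_\psi(v,v)-V_\psi(u,u)$, and $V_\psi(u,v)=0$ if $h=0$.

The sum $M_i=E_1+\dots+E_i$ is the minimum of the trace of $q^s$ over subspaces of dimension $i$. The first two derivatives of $q^s$ are bounded by $\lambda^C(q^s+\|\cdot\|^2)$. So for $i\le j+1$ we have $|M_i'|\le\lambda^C$, and $M_i-\lambda^Cs^2$ is concave. It follows that $M_i'$ has total variation at most $\lambda^C$. The same is true of $h'=M_{j+1}'-2M_j'+M_{j-1}'$. Integration by parts gives
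\begin{equation}\label{diag}
\int_{\{h\le\vartheta\}}(h')^2\,ds=\int h'\,d\min(h,\vartheta)\le\lambda^C\vartheta .
\end{equation}

At a point $s_0$ of analyticity where $h>0$, test $M_j(s)$ on the span of the first $j-1$ eigenfunctions at $s_0$ and of $u+(s-s_0)zv$. Minimizing the second order term over $z\in\mathbb C$ gives
\[
M_j''\le\lambda^C-2|V_\psi(u,v)|^2/h .
\]
Integrating this, and using the bound on the variation of $M_j'$, we obtain
\begin{equation}\label{offdiag}
\int_{\{h\le\vartheta\}}|V_\psi(u,v)|^2\,ds\le\lambda^C\vartheta .
\end{equation}
The required bound follows from \eqref{split}, \eqref{diag} and \eqref{offdiag}.
\end{proof}

The two estimates combine as follows. Suppose that $\|e^{2f}g\|_{C^r}\le M$ for all values of the $X_\psi$. Let $\mathcal G_\lambda$ be the event that $e^{2f}g\in\U$ and that some point of $[\lambda^2/4,\lambda^2]$ is not in its spectrum. Put $\vartheta=(\lambda/2)^{-3r/2}$. On $\mathcal G_\lambda$, Theorem \ref{main3} shows that the event of Proposition \ref{spacing} occurs for a set of $k$ of measure at least $\lambda^{-C_*}$. Integrating in $k$ gives
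\begin{equation}\label{final}
\mathbb P(\mathcal G_\lambda)\le\frac{\lambda^{C_1}(\lambda/2)^{-3r/2}}{\min\{b_\psi:\ |\psi|\le c_1\lambda\}}\qquad\text{for }\lambda\ge\lambda_0(g_0,r,M).
\end{equation}
The exponent $C_1$ depends only on $n$ and $B$, so we may assume that $r_0$ is much larger than $C_1+n$.

\begin{proof}(\textbf{Theorem \ref{main1}})
With $b_\psi=b|\psi|^{-r-n-1}$, the series \eqref{random} converges in $C^r$, uniformly in the $X_\psi$. By \eqref{final},
\[
\mathbb P(\mathcal G_\lambda)=O(\lambda^{C_1+n+1-r/2})=O(\lambda^{-r/4}).
\]
Sum over $\lambda=2^i\sqrt\Lambda$, $i\ge1$, to get the stated estimate. If $g\in\U$ and $b$ is small, then $e^{2f}g$ always lies in $\U$, and letting $\Lambda\to\infty$ gives the last assertion.
\end{proof}

\begin{proof}(\textbf{Theorem \ref{main2}})
We choose numbers $1=L_{r_0}<L_{r_0+1}<\cdots$ tending to infinity, and set
\[
b_\psi=|\psi|^{-r-n-1}\qquad\text{for }L_r\le|\psi|<L_{r+1}.
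\]
Then $f$ is smooth. For $|t|\le1$, the norm $\|e^{2tf}g\|_{C^r}$ has a bound $M$ that depends only on $g$, $r$ and $L_r$. We can therefore require inductively that $L_{r+1}\ge c_1\lambda_0(g_0,r,M)$.

If $L_{r+1}\le c_1\lambda<L_{r+2}$, then \eqref{final} applies to $tf$ with this value of $r$. Its denominator is at least $|t|(c_1\lambda)^{-r-n-2}$. For large $\lambda$ this gives $\mathbb P(\mathcal G_\lambda)\le1/(|t|\lambda)$, which is summable over dyadic $\lambda$.

Let $t\ne0$ be so small that $e^{2tf}g$ always lies in $\U$. By the Borel--Cantelli lemma, this metric almost surely has the Bethe--Sommerfeld property. By Fubini's theorem, almost every $f$ works for almost every such $t$.
\end{proof}

\begin{remark}
Sections 2 to 6 do not use the fact that $\rho$ is the Riemannian density. They apply to every operator $-\rho^{-1}\partial_i\,\rho g^{ij}\partial_j$ with $\rho$ near $1$ and $g$ near $g_0$, if $\Delta_g$ is read as the weighted Laplacian. For the acoustic operator $-c(x)^2\Delta$ and the perturbation $c\mapsto e^{-f}c$, formula \eqref{variation} holds with $n$ replaced by $2$. Hence Theorems \ref{main1} and \ref{main2} also hold for periodic acoustic media with nearly constant wave speed, in dimensions $n\ge3$.
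\end{remark}

\end{document}
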